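\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{conv}[theorem]{Convention}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Jcal}{\mathcal J}
\newcommand{\Rcal}{\mathcal R}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Pro}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\bN}{\mathbf N}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vdim}{vdim}
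\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\res}{res}

\title{The Chow ring of $\Mcal_g(X,d)$, for $X$ of low degree and $d$ large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complete intersection whose dimension is large compared to its degree. We give generators and relations for the Chow groups of the stack $\Mcal_g(X,d)$ of maps from smooth curves to $X$, in a range of codimensions that grows linearly with $d$. The presentation retains the torsion away from finitely many explicit primes. In genus zero the rational Chow ring is independent of $d$ in this range, and we write it in terms of the Chow rings of the powers of $X$. We end with a closed formula for cubic hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results and strategy of proof}
Pandharipande \cite{Pan} computed the rational Chow ring of $\Mcal_0(\Pro^r,d)$ and found that it does not depend on $d$. Cavalieri and Fulghesu \cite{CF22} determined the integral Chow ring for $d$ odd. Both computations use that the stack is a quotient of an open subset of a vector space. Here we treat targets cut out by equations, for which no such description is available, and source curves of any genus.

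Let $X\subset\Pro^r$ be a smooth complete intersection of forms $F_1,\dots,F_e$ of degrees $\delta_j\ge2$, and put $\delta=\max\delta_j$. Let $\Mcal_g(X,d)$ be the stack of degree $d$ maps from smooth genus $g$ curves to $X$. Let $\Bcal$ be the stack of smooth genus $g$ curves with a line bundle $L$ of degree $d$. We denote by $\Ccal$ its universal curve and by $\Ccal^{(a)}$ the relative symmetric powers.

Let $\Jcal_a\to\Ccal^{(a)}$ parameterize a divisor $D$ together with a tuple in $H^0(L|_D)^{r+1}$ defining a map $D\to X$. This stack is smooth. Restricting a map to $D$ gives
\[
\mathrm{ev}:\Mcal_g(X,d)\times_{\Bcal}\Ccal^{(a)}\to\Jcal_a .
\]
A class $\gamma\in A^{i+a}(\Jcal_a)$ thus defines $\kappa(\gamma)=\pr_*\mathrm{ev}^*\gamma\in A^i(\Mcal_g(X,d))$.

These classes satisfy an evident relation. Let $\Jcal_{a,b}$ parameterize two divisors $D,D'$ of degrees $a,b$ and a tuple on $D+D'$. It has maps $\res$ to $\Jcal_a\times_\Bcal\Ccal^{(b)}$ and $\add$ to $\Jcal_{a+b}$, and $\kappa$ respects the identification
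\begin{equation}\label{eq:rel}
\pr_*\gamma\sim\add_*\res^*\gamma,\qquad \gamma\in A^{i+a+b}(\Jcal_a\times_\Bcal\Ccal^{(b)}).
\end{equation}
Let $R^i_m$ be the quotient of $\bigoplus_{a\le m}A^{i+a}(\Jcal_a)$ by the relations \eqref{eq:rel} with $a+b\le m$.

\begin{maintheorem}[Prop.~\ref{prop:smooth}, Thm.~\ref{thm:jets}, Thm.~\ref{thm:rational}, Thm.~\ref{thm:genuszero}]
There are constants $r_0$ and $C$, depending only on $\delta_1,\dots,\delta_e$, such that the following holds for $r\ge r_0$. For hypersurfaces one may take
\[
r_0=2(\delta-1)\delta(\delta+1)(\delta+2).
\]
\begin{enumerate}
\item Take coefficients in a subring $\Lambda\subset\Q$ in which $\delta!$ and $\gcd(d,2g-2)$ are invertible. Let $m\ge\max(i,g,1)$ and $d\ge C^2m$. Then $\Mcal_g(X,d)$ has the expected dimension and is smooth outside codimension greater than $m$. The map
\[
\kappa:R^i_{Cm}\to A^i(\Mcal_g(X,d))
\]
is surjective, and an element of $R^i_m$ is killed by $\kappa$ if and only if it vanishes in $R^i_{Cm}$.
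\item For $\Lambda=\Q$ the generators may be taken from the products $\Ccal^a\times X^a$, with the relations of Definition~\ref{def:rational}.
\item For $g=0$, $\Lambda=\Q$ and $d\ge C^3(i+1)$ there is an isomorphism
\[
A^i(\Mcal_0(X,d))\cong\Rcal^i(X),
\]
compatible with products, where $\Rcal(X)$ is the ring below.
\end{enumerate}
\end{maintheorem}

Let $h$ be the hyperplane class of $X$. The ring $\Rcal(X)$ is the graded $\Q[c_1,c_2]$-algebra generated by symbols $\langle\gamma\rangle$ of degree $i$, for $\gamma\in A^{i+a}(X^a)$. The symbols are linear in $\gamma$ and invariant under permuting the factors, and they satisfy
\begin{gather}
\langle\gamma\times\gamma'\rangle=\langle\gamma\rangle\langle\gamma'\rangle,\qquad\langle1_X\rangle=0,\qquad\langle h\rangle=1,\label{eq:R1}\\
\langle(h_1^2+c_1h_1+c_2)\gamma\rangle=0,\qquad\langle(h_1+h_2+c_1)\gamma\rangle=\langle\Delta^*\gamma\rangle.\label{eq:R2}
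\end{gather}
Here $h_j$ comes from the $j$-th factor, $\Delta$ is the diagonal of the first two factors, and the brackets are extended $\Q[c_1,c_2]$-linearly. The degree $d$ does not appear.

The proof has three stages. In Section~\ref{sec:genrel} we prove the presentation for equations that are affine-linear along the orbits of a suitable vector group.

In Section~\ref{sec:elim} we reduce to that case. We split the equations $F(f)=0$ into a bounded number of blocks. For each block we adjoin to $f$ two vectors $w_1,w_2$ for which $F(f+y_1w_1+y_2w_2)$ is affine-linear in $y$. The space of such choices is proper, and it has virtual degree dividing a power of $\delta!$. The problem for $f$ is therefore a direct summand of a linear problem.

In Sections~\ref{sec:base} and~\ref{sec:rational} we remove the base points and replace divisors by tuples of points.

\subsection{History, motivation, and considerations}
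Besides \cite{Pan,CF22}, the known computations for homogeneous targets include the integral Chow ring of $\Mcal_0(\Pro^r,2)$ \cite{CF26} and Oprea's theorem that the cohomology of genus zero stable maps to $\mathrm{SL}$ flag varieties is tautological \cite{Opr}.

For other targets the guiding expectation is that of Cohen, Jones and Segal \cite{CJS}: spaces of rational curves of large degree should approximate spaces of continuous maps. Browning and Sawin \cite{BS} described the cohomology in a stable range for affine hypersurfaces of low degree. Asymptotics in Grothendieck rings are studied in \cite{BB,Bur}. A homotopy-theoretic version for rationally connected varieties, after stabilization, appears in \cite{Stab}. De Jong and Starr \cite{dJS} proved rational connectedness of spaces of rational curves on complete intersections of low degree.

These results do not determine Chow groups, which in our setting can be infinite-dimensional (Section~\ref{sec:cubics}). We know of no earlier description of the Chow groups of such spaces in a range of codimensions growing with $d$.

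Several ideas come from earlier work.
\begin{itemize}
\item Linear spaces with high contact were used to study Chow groups by Roitman \cite{Roi} and by Esnault, Levine and Viehweg \cite{ELV}. Ruled surfaces through a curve are central to \cite{dJS}.
\item The relation \eqref{eq:rel} is modeled on nonabelian Poincar\'e duality \cite{GL}, and $\Rcal(X)$ resembles Haefliger's model for spaces of sections \cite{Hae}.
\item Lemma~\ref{lem:flat} follows the approach of Pugin, Sawin and Hase-Liu, which combines Katz's estimates with bounds on critical loci; see \cite{HL}.
\item We remove base points using the envelope of \cite{CF22}.
\end{itemize}

We do not compute the ring outside the stable range, or its torsion at the excluded primes. Our constant $C$ is exponential in $e\delta$, and we have not optimized $r_0$.

\subsection{Notation}
The ground field is algebraically closed of characteristic zero. Chow groups have coefficients in $\Lambda$. The letter $i$ denotes a codimension, and $m$ a bound on the degrees of divisors, which we call the \emph{level}. We write $W_a$ for the space of polynomials in $t$ of degree at most $a$. If $N$ is a bundle on a family of curves $\pi$ with $R^1\pi_*N=0$, then $\Gamma(N)$ is the total space of $\pi_*N$.

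\begin{conv}
Our schemes arise as zero schemes of sections of vector bundles on smooth varieties, so they have a virtual dimension. We write $A^i=A_{\vdim-i}$. \emph{Restriction} to a zero scheme means the refined Gysin map \cite[Chapter 6]{Ful}. A morphism to a smooth variety has \emph{excess at most $\varepsilon$} if the dimensions of its fibers exceed the virtual relative dimension by at most $\varepsilon$.
\end{conv}

\section{A Presentation of the Stack $\Mcal_g(X,d)$}

For $d>2g$, the stack $\Bcal$ is the quotient of a smooth open subset of a Hilbert scheme by $\GL_{d+1-g}$. By the definition of equivariant Chow groups \cite{EG}, we may replace $\Bcal$ by a smooth quasi-projective variety $B$, carrying a family $\pi:\Ccal\to B$ and a line bundle $L$. Products of $B$-schemes are taken over $B$. Put
\[
V=\Gamma(L)^{r+1},\qquad\bN=\bigoplus_jL^{\delta_j},\qquad F=(F_j):V\to\Gamma(\bN),\qquad Q=F^{-1}(0).
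\]
Then $\Mcal_g(X,d)$ becomes the open set $M\subset Q$ of tuples without base points, and $\Jcal_a$ becomes a smooth scheme $J_a$.

\begin{conv}
We assume that $\Ccal$ has a section $o$, and a relative effective divisor $o'$ of degree $2g+1$ disjoint from $o$.
\end{conv}

This is no loss of generality. The base change $\Ccal\to B$ provides $o$. If $H$ is a line bundle of degree $\gcd(d,2g-2)$, then $\pi_*(c_1(H)\cap-)/\deg H$ is a left inverse to this pull-back. It commutes with $\kappa$ and respects \eqref{eq:rel}. Next, the divisors in $|(2g+1)o|$ avoiding $o$ form an affine bundle over the base. Passing to it provides $o'$ and changes no Chow group.

We need one dimension estimate.

\begin{lemma}\label{lem:flat}
There is $r_0$, as in the Main Theorem, with the following property. Let $r\ge r_0$ and $0\le d'\le d\le2d'$. For $f\in W_d^{r+1}$ and $w_1,w_2\in W_{d'}^{r+1}$, the coefficients in $y$ and $t$ of the polynomials
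\[
F_j(y_0f+y_1w_1+y_2w_2)
\]
form a regular sequence of functions of $(f,w_1,w_2)$.
\end{lemma}

\begin{proof}
First let $e=1$. The coefficients define a map $\Phi$ to
\[
U=\bigoplus_{|I|=\delta}y^IW_{I_0d+(I_1+I_2)d'}.
\]
Consider the $(\delta+1)(\delta+2)$ elements
\[
u=\lambda_0t^{\eta(d-d')}y_0+\lambda_1y_1+\lambda_2y_2,
\]
where $\eta\in\{0,1\}$ and $\lambda$ runs over $\binom{\delta+2}2$ general vectors. For fixed $\eta$, the spaces $u^\delta W_{\delta d'}$ span $\bigoplus_I y^It^{\eta I_0(d-d')}W_{\delta d'}$. Since $d\le2d'$, the two values of $\eta$ together give all of $U$.

Thus $\alpha\in U^\vee$ is determined by the functionals $\alpha_u=\alpha(u^\delta\,\cdot\,)$ on $W_{\delta d'}$. Let $\rho(\alpha)$ be the largest rank of the pairings that they induce between $W_{d'}$ and $W_{(\delta-1)d'}$. For $\rho\le d'$, the functionals of rank at most $\rho$ form the cone over a secant variety of the rational normal curve \cite[Proposition 9.7]{Har}, of dimension at most $2\rho$. For $\rho=d'+1$ they form a space of dimension $\delta d'+1$. Both numbers are at most $\delta\rho$, so
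\begin{equation}\label{eq:rankdim}
\dim\{\alpha:\rho(\alpha)\le\rho\}\le\delta(\delta+1)(\delta+2)\rho .
\end{equation}

Fix $\alpha\ne0$ and $u$ attaining $\rho=\rho(\alpha)$. The kernel $K\subset W_{(\delta-1)d'}$ of the pairing has codimension $\rho$. At a point $t_0$ where its Wronskian is nonzero, its nonzero elements vanish to order at most $(\delta-1)d'-\rho$.

Put $s=\lceil\rho/(\delta-1)\rceil$, and let $x\in W_{d'}^{r+1}$ vanish at $t_0$ to order at least $d'+1-s$. Suppose that $ux$ is a critical point of $\alpha\circ\Phi$. Differentiating in the directions $uW_{d'}^{r+1}$ shows that each $\partial_lF(x)$ lies in $K$. It also vanishes at $t_0$ to order greater than $(\delta-1)d'-\rho$, so it is zero. Since $X$ is smooth, $x=0$.

The critical locus of $\alpha\circ\Phi$ is therefore a cone meeting a linear space of dimension $(r+1)s$ only at the origin. Its codimension $\chi(\alpha)$ is at least $(r+1)\rho(\alpha)/(\delta-1)$. For $r\ge r_0$, the bound \eqref{eq:rankdim} gives
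\begin{equation}\label{eq:critdim}
\dim\{\alpha:\chi(\alpha)\le\chi\}\le\chi/2\qquad\text{for all }\chi.
\end{equation}

Specialize to a finite field of large characteristic, preserving \eqref{eq:critdim} and $\dim\Phi^{-1}(0)$. Let $v$ be the number of variables, and let $\psi$ be a nontrivial additive character of $\mathbb F_q$. Katz's estimate \cite{Katz} says that if a form of degree prime to $q$ has critical locus of codimension $\chi$, then its exponential sum is $O(q^{v-\chi/2})$. The constant depends only on $v$ and the degree. Hence, over all finite extensions $\mathbb F_q$,
\[
\#\Phi^{-1}(0)(\mathbb F_q)=q^{-\dim U}\sum_\alpha\sum_x\psi(\alpha(\Phi(x)))=O(q^{v-\dim U}).
\]
By Lang--Weil, $\Phi^{-1}(0)$ has codimension $\dim U$, as required.

Now let $e$ be arbitrary, and choose $n$ larger than all the hypersurface bounds $r_0(\delta_j)$. It suffices to find a linear map $\phi:\mathbb A^{en}\to\mathbb A^{r+1}$ such that $F_j\circ\phi$ is the Fermat form in the $j$-th block of $n$ variables. Indeed, our sequence of forms then becomes regular after a linear substitution, so it is regular.

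The coefficients of the $F_j\circ\phi$ are forms in $\phi$, and their number $\mu$ is independent of $r$. Take a nontrivial linear combination $G$ of them. For a suitable linear form $\lambda$, the top degree part of $G$ restricts on the maps $\lambda\otimes x$ to a nontrivial combination of the $F_j(x)$. The critical locus of that combination meets the cone over $X$ only at $0$, so it has dimension at most $e$. It follows that the critical loci of the top degree part of $G$, and of $G$ itself, have codimension at least $r+1-e$.

The Jacobian of the $\mu$ forms thus drops rank in codimension at least $r+1-e-\mu$. For large $r$ this exceeds $\mu$, so the forms are a regular sequence. They define a faithfully flat map, and surjectivity provides $\phi$.
\end{proof}

We take $r_0\ge\sum_j\delta_j(\delta_j+1)(\delta_j+2)$, which is automatic for hypersurfaces. Put
\[
\varepsilon=2g\sum_j\delta_j\binom{\delta_j+2}2 .
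\]

\begin{corol}\label{cor:excess}
Let $L'$ be a line bundle on $\Ccal$ of degree $d'$, with $2g\le d'\le d\le2d'-2g$. The coefficients in $y$ of $F(y_0f+y_1w_1+y_2w_2)$ define a morphism
\[
\Phi:V\times\Gamma(L')^{2(r+1)}\to\Gamma\Big(\bigoplus_j\Sym^{\delta_j}(L\oplus L'\oplus L')\Big)
\]
of excess at most $\varepsilon$. The morphism $F:V\to\Gamma(\bN)$ has excess at most $\varepsilon$ for all $d\ge2g$.
\end{corol}

\begin{proof}
By homogeneity it suffices to bound the zero fiber on a single curve. Choose a point, a local parameter $t$, and local trivializations of $L$ and $L'$. By Riemann--Roch, $L$ has sections $t^a+O(t^{a+1})$ for $0\le a\le d-2g$, and similarly for $L'$. Restrict to their span, and give weight $a$ to the corresponding coordinates.

The coefficient of $y^It^n$ involves only monomials of weight at most $n$. Its part of weight $n$ is the corresponding form of Lemma~\ref{lem:flat}, for the degrees $d-2g$ and $d'-2g$. By semicontinuity, the codimension of the zero fiber is at least the number of those forms. This number falls short of the rank of the target by at most $\varepsilon$. For $F$, take $d'=d$ and use only the forms that do not involve $w_1,w_2$.
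\end{proof}

\section{Generators and Relations}\label{sec:genrel}

Let $N$ be a vector bundle on $\Ccal$ such that $H^1(N(-D))=0$ on each fiber whenever $D$ is effective of degree at most $m$. Let $\sigma:Y\to\Gamma(N)$ be a morphism. Define
\[
Y_\infty=\sigma^{-1}(0),\qquad Y_a=\{\sigma|_D=0\}\subset Y\times\Ccal^{(a)},
\]
and let $Y_{a,b}\subset Y_a\times\Ccal^{(b)}$ be the locus where $\sigma$ vanishes on the sum of the two divisors.

\begin{defi}
The group $T^i_m(Y)$ is the quotient of $\bigoplus_{a\le m}A^{i+a}(Y_a)$ by the relations
\begin{equation}\label{eq:relT}
\pr_*\gamma\sim\add_*(\gamma|_{Y_{a,b}}),\qquad\gamma\in A^{i+a+b}(Y_a\times\Ccal^{(b)}),\quad a+b\le m.
\end{equation}
The map $\kappa:T^i_m(Y)\to A^i(Y_\infty)$ restricts a class to $Y_\infty\times\Ccal^{(a)}$, which is the zero scheme in $Y_a$ of a section of $\Gamma(N(-D))$, and pushes it forward.
\end{defi}

It is convenient to allow other parameter spaces. Let $P\to Y$ be proper, and let $D$ be a family over $P$ of divisors of degree $a\le m$ on which $\sigma$ vanishes. A class $\gamma$ on $P$ pushes forward to $Y_a$ and defines a \emph{symbol} $[D,\gamma]$. If $D\le D'$ and $\deg D'\le m$, then \eqref{eq:relT} gives
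\begin{equation}\label{eq:symbol}
[D,\gamma]=[D',\gamma|_{\{\sigma|_{D'}=0\}}].
\end{equation}

Proper push-forward, flat pull-back, Gysin maps and Chern classes act on the groups $T_m$ and commute with $\kappa$. These groups are invariant under affine bundles. They also satisfy right exact excision, being cokernels of maps of Chow groups.

\begin{propos}\label{prop:linear}
Let $N,K_1,K_2$ be line bundles such that $NK_1^{-1}$, $NK_2^{-1}$ and $K_1K_2N^{-1}$ have degree at least $m+2g$. Put $S=\Gamma(NK_1^{-1}\oplus NK_2^{-1})$. Suppose that the vector group $\Gamma(K_1\oplus K_2)$ acts on $Y$, and that
\[
(\ell,\sigma):Y\to S\times\Gamma(N)
\]
has excess at most $\varepsilon$ and satisfies
\[
\ell(x+y)=\ell(x),\qquad\sigma(x+y)=\sigma(x)+\ell_1(x)y_1+\ell_2(x)y_2 .
\]
If $m\ge3n+2g$ for an integer $n\ge\max(i+\varepsilon,0)$, then $\kappa:T^i_m(Y)\to A^i(Y_\infty)$ is an isomorphism.
\end{propos}

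\begin{proof}
Write $E_D=\Gamma(N(-D))$. For a point $\ell\ne0$ of $S$, let $Z_\ell$ be the common zero divisor of $\ell_1$ and $\ell_2$. The kernel of $K_1\oplus K_2\to N(-Z_\ell)$ is $K_1K_2N^{-1}(Z_\ell)$, which has no $H^1$. Also, $\deg N(-Z_\ell)\ge\min_j\deg K_j\ge m+2g$. For $\deg D\le m$ we obtain
\begin{equation}\label{eq:image}
\ell\cdot\Gamma(K_1\oplus K_2)=E_{Z_\ell},\qquad E_{Z_\ell}+E_D=E_{\gcd(Z_\ell,D)} .
\end{equation}
Let $S_a\subset S\times\Ccal^{(a)}$ be the locus $\ell|_D=0$. It has codimension $2a$ for $a\le m+1$.

\smallskip
\emph{Step 1: the group $T^i_m(Y)$ is generated by classes supported over the $S_a$.}

Let $Z\subset Y_a$ be a subvariety, and let $P$ be the closure of its image in $S\times\Ccal^{(a)}$. Assume that $P\not\subset S_a$. After a proper birational modification $P'\to P$, the generic divisor $\gcd(Z_\ell,D)$ extends to a family $D'\le D$ on which $\ell$ vanishes.

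By \eqref{eq:image}, the map $\Gamma(K_1\oplus K_2)\to E_{D'}/E_D$ is split surjective over a dense affine open subset $P^\circ\subset P$, above which we may assume that $P'=P$. Over $P^\circ$, the action identifies $\{\sigma|_{D'}=0\}$ with the total space of $E_{D'}/E_D$ over $\{\sigma|_D=0\}$. Thus $[Z]$ is there the restriction of a class on $\{\sigma|_{D'}=0\}$.

Extend that class to a class $\gamma$ over $P'$. By \eqref{eq:symbol} and excision, $[Z]-[D',\gamma]$ is represented by a cycle on $Y_a$ lying over $P\setminus P^\circ$. Induction on $\dim P$ proves the claim. The same argument applies after any base change on $S$.

\smallskip
By the bound on the excess, a class in $A^{i+a}(Y_a)$ is zero if it is supported over a subset of $S\times\Ccal^{(a)}$ of codimension greater than $n+a$. Step 1 therefore has two consequences, which persist after smooth base change on $S$.
\begin{enumerate}
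\item[(a)] The group $T^i_m(Y)$ is generated in level at most $n$.
\item[(b)] Removing from $S$ a closed subset of codimension greater than $n$ changes neither $T^i_m(Y)$ nor $A^i(Y_\infty)$.
\end{enumerate}
For (b), apply Step 1 over the closed subset. The map $S_a\to S$ is finite away from $\{\ell=0\}$, and that locus has codimension greater than $n+m$. So the relevant part of $S_a$ has codimension greater than $n+a$.

\smallskip
\emph{Step 2: we may assume that there are a family $D_0$ of divisors of degree $a_0=2n+2g$ and a linear map $\tau:E_{D_0}\to\Gamma(K_1\oplus K_2)$ with $\ell\cdot\tau(z)=z$.}

By (b) we may remove the image of $S_{n+1}$. The zero scheme $\mathcal Z\subset\Ccal\times S$ of $\ell$ is then finite over $S$, with fibers of length at most $n$. After passing to an affine bundle \cite{Jou}, we may assume that $S$ is affine.

The map $\pi_*\Ocal(a_0o)\to\pi_*\Ocal_{\mathcal Z}(a_0o)$ is surjective, by Nakayama's lemma. Hence a finite set of global sections of $I_{\mathcal Z}(a_0o)$ spans, on every fiber, a space of dimension at least $a_0+1-g-n>n$. Replace $S$ by the trivial bundle of linear combinations of these sections. Let $u$ be the tautological combination. It vanishes identically on fibers only in codimension greater than $n$.

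The kernel of $K_1\oplus K_2\to I_{\mathcal Z}N$ receives the Koszul map from $K_1K_2N^{-1}$, with cokernel supported on $\mathcal Z$. It therefore has no $R^1\pi_*$, and $\pi_*(K_1\oplus K_2)\to\pi_*(I_{\mathcal Z}N)$ is surjective. Since the base is affine, the map
\[
u:\pi_*N(-a_0o)\to\pi_*(I_{\mathcal Z}N)
\]
lifts to $\pi_*(K_1\oplus K_2)$. Use (b) to remove the fibers on which $u=0$, and put $D_0=\operatorname{div}u$. The lift is the required map $\tau$.

\smallskip
\emph{Step 3: the inverse of $\kappa$.}

For any family $D'\ge D_0$, the map $\varrho(x)=x-\tau(\sigma(x))$ identifies $\{\sigma|_{D'}=0\}$ with the bundle $E_{D'}$ over $\{\sigma=0\}$. For $\xi\in A^i(Y_\infty)$ put $s(\xi)=[D_0,\varrho^*\xi]$. Then $\kappa s(\xi)=\xi$.

Conversely, take $\gamma\in A^{i+a}(Y_a)$ with $a\le n$. Let $\xi$ be its restriction to $Y_\infty\times\Ccal^{(a)}$. Its restriction to $\{\sigma|_{D+D_0}=0\}$ must be $\varrho^*\xi$. Since $a+a_0\le m$, two applications of \eqref{eq:symbol} give
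\[
[D,\gamma]=[D+D_0,\varrho^*\xi]=[D_0,\varrho^*\xi]=s(\pr_*\xi)=s\kappa(\gamma).
\]
By (a), $s$ is inverse to $\kappa$.
\end{proof}

\section{Eliminating the equations}\label{sec:elim}

Put $\beta=\lfloor d/5\rfloor$. A \emph{block} is a subsheaf $N=L^{\delta_j}(-G)\subset\bN$, with $G$ a relative effective divisor and $3\beta\le\deg N\le3\beta+2g$. We first treat one block.

\begin{propos}\label{prop:block}
Let $N$ be a block, and let $\iota:E\to\Gamma(\bN)$ be any map of vector bundles on $B$. Put
\[
Y=\{(f,z',z)\in V\times E\times\Gamma(N):F(f)=\iota(z')+z\},\qquad\sigma=z .
\]
If $n\ge\max(i+\varepsilon,0)$ and $3n+2g\le m\le\beta-4g$, then $\kappa:T^i_m(Y)\to A^i(Y_\infty)$ is an isomorphism.
\end{propos}

\begin{proof}
Put $K=\Ocal(2\beta o)$ and $L'=LK^{-1}$. The degree $d'=d-2\beta$ satisfies the hypothesis of Corollary~\ref{cor:excess}. Let $\widehat Y$ parameterize a point of $Y$, nonzero vectors $w_1,w_2\in\Gamma(L')^{r+1}$, and sections $\ell_1,\ell_2\in\Gamma(NK^{-1})$, such that
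\begin{equation}\label{eq:linearize}
F(f+y_1w_1+y_2w_2)=F(f)+y_1\ell_1+y_2\ell_2
\end{equation}
as polynomials in $y_1,y_2$. The group $\Gamma(K\oplus K)$ acts on $\widehat Y$ by
\[
f\mapsto f+y_1w_1+y_2w_2,\qquad z\mapsto z+y_1\ell_1+y_2\ell_2,
\]
fixing $z'$, $w$ and $\ell$. Since $\widehat Y$ is open in a base change of $\Phi$, the map $(\ell,\sigma)$ has excess at most $\varepsilon$.

The torus $\G_m^2$ acts freely by scaling the pairs $(w_j,\ell_j)$. Let $\wt Y$ be the quotient. Apply Proposition~\ref{prop:linear} equivariantly, that is, over the product of $B$ with two large projective spaces, where $K_1$ and $K_2$ are twists of $K$. We find that
\[
\kappa:T^i_m(\wt Y)\to A^i(\wt Y_\infty)
\]
is an isomorphism. We show that the map for $Y$ is a direct summand of this one.

Let $\Pro=\Pro(\Gamma(L')^{r+1})$. The $\ell_j$ are determined by $f$ and $w$. Thus $\wt Y\subset Y\times\Pro\times\Pro$ is the zero scheme of a section of a bundle
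\[
\mathcal V=\bigoplus_{1\le I_1+I_2\le\delta}\Ocal(I_1,I_2)\otimes\mathcal V_I,
\]
with each $\mathcal V_I$ pulled back from $B$. The components of this section are the coefficients of $y^I$ on the left of \eqref{eq:linearize}, taken modulo $\Gamma(NK^{-1})$ when $I_1+I_2=1$. Since $d'+1-g\ge(d+1)/2$, we have
\[
\operatorname{rk}\mathcal V\le\sum_j\binom{\delta_j+2}2(\delta_jd+1)<(r+1)(d'+1-g).
\]
So $\operatorname{rk}\mathcal V$ is at most the fiber dimension of $\Pro$.

On a fiber of $\Pro\times\Pro$, with hyperplane classes $\zeta_1,\zeta_2$, we have
\[
c_{\mathrm{top}}(\mathcal V)=\prod_I(I_1\zeta_1+I_2\zeta_2)^{\operatorname{rk}\mathcal V_I}.
\]
No monomial of this degree vanishes. By Gauss's lemma, the greatest common divisor of the coefficients is a product of numbers $\gcd(I_1,I_2)\le\delta$, so it is a unit in $\Lambda$. Hence there is a homogeneous $\theta\in\Lambda[\zeta_1,\zeta_2]$ such that $\theta\,c_{\mathrm{top}}(\mathcal V)$ has degree one on the fibers.

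Let $p:\wt Y\to Y$ be the projection. Let $p^!$ be flat pull-back to $Y\times\Pro\times\Pro$ followed by restriction. Then
\[
p_*(\theta\cap p^!\gamma)=\gamma
\]
on the Chow groups of every $Y$-scheme. Both operations act on $T_m$ and commute with $\kappa$, which proves the assertion.
\end{proof}

\begin{lemma}\label{lem:blocks}
If $\beta\ge\max(4,2g+1)$, there are blocks $N_1,\dots,N_\nu$, with $\nu\le7e\delta$, such that
\[
\bigoplus_l\Gamma(N_l(-D))\to\Gamma(\bN(-D))
\]
is surjective whenever $\deg D\le\beta-2g$.
\end{lemma}

\begin{proof}
Fix $j$ and put $A=\lfloor(\delta_jd-3\beta)/(2g+1)\rfloor$. Take the blocks
\[
L^{\delta_j}\big(-a\,o'-(2g+1)(A-a)\,o\big),
\]
where $a$ increases from $0$ to $A$ in steps of $\lfloor2\beta/(2g+1)\rfloor$, the last step possibly being shorter. There are at most $7\delta$ of them, and their sum is $L^{\delta_j}$. Each block after the first meets the sum of the preceding ones in a line bundle of degree at least $\beta$. After twisting by $-D$ this line bundle has no $H^1$, and the claim follows by induction.
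\end{proof}

We now take $\sigma=F:V\to\Gamma(\bN)$, so that $V_\infty=Q$.

\begin{theorem}\label{thm:Q}
There is a constant $C$, depending only on the $\delta_j$, with the following property. If $m\ge\max(i,g,1)$ and $d\ge C^2m$, then $\kappa:T^i_{Cm}(V)\to A^i(Q)$ is surjective, and the kernel of $\kappa$ on $T^i_m(V)$ maps to zero in $T^i_{Cm}(V)$.
\end{theorem}

\begin{proof}
Put $m_l=4^{l-1}(3m+3\varepsilon+2g)$. Since $\nu$ and $\varepsilon/m$ are bounded, we can choose $C$ so that Lemma~\ref{lem:blocks} applies and
\[
m_1+\dots+m_\nu\le Cm\le\beta-4g.
\]
Consider
\[
Y=\{(f,z_1,\dots,z_\nu):z_l\in\Gamma(N_l),\ F(f)=z_1+\dots+z_\nu\}.
\]
For $\mathbf a=(a_1,\dots,a_l)$, define $Y_{\mathbf a}\subset Y\times\prod_{j\le l}\Ccal^{(a_j)}$ by the conditions $z_j|_{D_j}=0$ for $j\le l$ and $z_j=0$ for $j>l$. Let $T(l)$ be the quotient of
\[
\bigoplus_{a_j\le m_j}A^{i+a_1+\dots+a_l}(Y_{\mathbf a})
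\]
by the relations \eqref{eq:relT} in each of the $l$ variables. Thus $T(0)=A^i(Q)$.

Applying $\kappa$ in the last variable gives a map $T(l)\to T(l-1)$. We claim that it is an isomorphism. Use Proposition~\ref{prop:block} over the base $\prod_{j<l}\Ccal^{(a_j)}$, with
\[
E=\bigoplus_{j<l}\Gamma(N_j(-D_j)),\qquad n=m+\varepsilon+m_1+\dots+m_{l-1}.
\]
Here $3n+2g=m_l$. The proposition shows that imposing the relations in the last variable yields exactly the groups that generate $T(l-1)$. Apply it again with an extra factor $\Ccal^{(b)}$ in the base. This shows that the relations in the other variables map onto the relations of $T(l-1)$. The claim follows, and therefore
\begin{equation}\label{eq:multi}
T(\nu)\cong A^i(Q).
\end{equation}

It remains to pass from $\nu$ divisors to one. Let $D$ be a family of divisors of degree at most $Cm$, over a product of symmetric powers. By Lemma~\ref{lem:blocks}, the map
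\[
\{z_1|_D=\dots=z_\nu|_D=0\}\longrightarrow\{F(f)|_D=0\}
\]
is an affine bundle, so it identifies Chow groups. These identifications commute with enlarging $D$ and with $\kappa$, because all the pull-backs involved are Gysin maps along linear maps of vector bundles \cite[Section 6.6]{Ful}.

Taking every $D_l$ equal to $D$ defines a map $T^i_m(V)\to T(\nu)$. In the other direction, restrict a class on $Y_{\mathbf a}$ to the locus where every $z_l$ vanishes on $D=\sum D_l$, and regard the result as a symbol for $V$. By \eqref{eq:symbol}, enlarging $D$ does not change this symbol. So the construction respects the relations and defines a map $T(\nu)\to T^i_{Cm}(V)$.

The composite $T^i_m(V)\to T^i_{Cm}(V)$ replaces $D$ by $\nu D$, so it is the natural map. It factors through \eqref{eq:multi}, compatibly with $\kappa$. Both assertions follow.
\end{proof}

\section{Relations from base points}\label{sec:base}

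We keep the assumptions $m\ge\max(i,g,1)$ and $d\ge C^2m$, enlarging $C$ as needed. Put $n=m+\varepsilon$.

\begin{propos}\label{prop:smooth}
The scheme $M$ has the expected dimension, and is smooth outside codimension greater than $m$.
\end{propos}

\begin{proof}
For each block $N_l$, form $\wt Y_\infty\to Q$ as in Proposition~\ref{prop:block}, with $E=0$. Its fibers are nonempty, because $c_{\mathrm{top}}(\mathcal V)\ne0$, and they have at least their virtual dimension. By the bound on the excess, the locus where $\ell_1,\ell_2$ have more than $n$ common zeros has dimension less than $\vdim\wt Y_\infty-m$.

Hence, for $f$ outside a subset of dimension less than $\vdim Q-m$, each of these fibers contains a point with at most $n$ common zeros. By \eqref{eq:linearize} and \eqref{eq:image}, the image of the differential $dF_f$ contains $\Gamma(N_l(-D_l))$ for some $D_l$ of degree at most $n$. By Lemma~\ref{lem:blocks}, it contains $\Gamma(\bN(-D))$ for $D=\sum D_l$.

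If $f\in M$, the image also surjects onto $H^0(\bN|_D)$, because $X$ is smooth and $H^0(L)\to H^0(L|_D)$ is surjective. So $dF_f$ is surjective. Every component of $M$ has dimension at least $\vdim Q$, and the proposition follows.
\end{proof}

In particular, the Chow groups of $M$ in codimension at most $m$ agree with those of its smooth locus, and carry intersection products.

\begin{theorem}\label{thm:jets}
The map $\kappa:R^i_{Cm}\to A^i(M)$ is surjective, and the kernel of $\kappa$ on $R^i_m$ maps to zero in $R^i_{Cm}$.
\end{theorem}

\begin{proof}
The open subset of $V_a$ where $f$ has no base point on $D$ is an affine bundle over $J_a$. Restriction to these open sets carries \eqref{eq:relT} to \eqref{eq:rel}. It therefore defines surjections $T^i_m(V)\to R^i_m$, and likewise at the higher levels we use. Under $\kappa$ they correspond to the surjection $A^i(Q)\to A^i(M)$. The first assertion now follows from Theorem~\ref{thm:Q}.

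Let $C_0$ be the constant of that theorem. We claim that every class in $A^i(Q)$ supported on $Q\setminus M$ equals $\kappa(x')$ for some $x'$ of level at most $C_0m+\delta n$ whose image in $R^i_{C_0m+\delta n}$ is zero.

Let $G$ be the universal divisor over $\Ccal^{(j)}$. Let $Q^{(j)}\subset V^{(j)}$ be the analogues of $Q\subset V$ for the base $\Ccal^{(j)}$ and the line bundle $L(-G)$. The map $V^{(j)}\to V$ is proper, and
\[
\vdim Q^{(j)}=\vdim Q-j\Big(r-\sum_l\delta_l\Big).
\]
Tuples with more than $n$ base points lie in the image of $Q^{(n+1)}$. By Corollary~\ref{cor:excess}, this image is too small to support a cycle in $A^i(Q)$. A subvariety whose generic point has exactly $j$ base points lifts birationally to $Q^{(j)}$. So it suffices to treat classes coming from $Q^{(j)}$ with $1\le j\le n$.

By Theorem~\ref{thm:Q}, such a class is a sum of classes $\kappa(\gamma)$, with $\gamma$ on $V^{(j)}_a$ and $a\le C_0m$. Restrict $\gamma$ to the locus where $F(f)$, viewed as a section of $\bN$, vanishes on $D+\delta G$. This gives a symbol for $V$ with the required image in $A^i(Q)$. On its support, $f$ has a base point on $D+\delta G$, so its image in the group $R$ is zero. This proves the claim.

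Now let $x\in R^i_m$ satisfy $\kappa(x)=0$, and lift it to $\tilde x\in T^i_m(V)$. The class $\kappa(\tilde x)$ is supported on $Q\setminus M$, so it equals $\kappa(x')$ for some $x'$ as in the claim. By Theorem~\ref{thm:Q}, the difference $\tilde x-x'$ vanishes at level $C_0(C_0m+\delta n)$. Hence so does $x$.
\end{proof}

\section{Relations from diagonals}\label{sec:rational}

From now on $\Lambda=\Q$. Put $\Xcal=J_1$. This is the $\G_m$-bundle over $\Ccal\times X$ associated with $L\boxtimes\Ocal_X(-1)$. Hence
\begin{equation}\label{eq:torus}
A^*(\Xcal^a)=\frac{A^*(\Ccal^a\times X^a)}{(h_j-c_1(L_j))_{j=1,\dots,a}},
\end{equation}
where $L_j$ comes from the $j$-th factor. Evaluating at $a$ points and pushing forward defines $\kappa:A^{i+a}(\Xcal^a)\to A^i(M)$. Let $H_{jl}\subset\Ccal^a$ and $\Delta_{jl}:\Xcal^{a-1}\to\Xcal^a$ be the diagonals.

\begin{defi}\label{def:rational}
The group $\Rcal^i_m$ is the quotient of $\bigoplus_{a\le m}A^{i+a}(\Xcal^a)$ by the following relations.
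\begin{itemize}
\item[(S)] A class is unchanged by permuting the factors.
\item[(F)] For a class on $\Xcal^{a-1}\times\Ccal$, the pull-back to $\Xcal^a$ equals the push-forward to $\Xcal^{a-1}$.
\item[(D)] For a class $\gamma$ on $\Xcal^a$, we have $[H_{12}]\cdot\gamma=\Delta_{12}^*\gamma$.
\end{itemize}
\end{defi}

The map $\kappa$ respects these relations, by the projection formula. Put $\wt J_a=J_a\times_{\Ccal^{(a)}}\Ccal^a$. Let $\varphi:\wt J_a\to J_a$ be the quotient by the symmetric group, and let $\rho:\wt J_a\to\Xcal^a$ be evaluation at the $a$ points.

\begin{lemma}\label{lem:diag}
The map $\rho^*:A^*(\Xcal^a)\to A^*(\wt J_a)$ is surjective. Its kernel is spanned by classes $[H_{jl}]\cdot\gamma$ with $\rho^*\Delta_{jl}^*\gamma=0$.
\end{lemma}

\begin{proof}
We use induction on $a$. For $a\le1$ the map $\rho$ is an isomorphism. In general it is a morphism of smooth $\Ccal^a$-schemes. Over a partial diagonal $H\cong\Ccal^b$, with $b<a$, it factors as
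\[
\wt J_a|_H\longrightarrow\wt J_b\xrightarrow{\ \rho\ }\Xcal^b\longrightarrow\Xcal^a|_H .
\]
The first map is an iterated affine bundle, and the last has a retraction. Thus pull-back is surjective over $H$.

Now let $H=\bigcup H_{jl}$. The Chow groups over $H$ are the quotient of the direct sum of those over the $H_{jl}$ by those over the pairwise intersections. Pull-back is surjective on all these terms. Hence it is surjective over $H$, and its kernel over $H$ is generated by the kernels over the $H_{jl}$.

Outside $H$ the map $\rho$ is an isomorphism. Compare the long exact sequences of motivic cohomology with supports over $H$ for $\Xcal^a$ and $\wt J_a$. They show that $\rho^*$ is surjective, and that its kernel comes from the kernel over $H$.

Finally, $H_{jl}$ is a retract of $\Ccal^a$. By the torus bundle description, every class on $\Xcal^a|_{H_{jl}}$ is thus the restriction of a class $\gamma$ on $\Xcal^a$. The factorization above shows that it lies in the kernel exactly when $\rho^*\Delta_{jl}^*\gamma=0$.
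\end{proof}

\begin{theorem}\label{thm:rational}
Let $m\ge\max(i,g,1)$ and $d\ge C^2m$. Then $\kappa:\Rcal^i_{Cm}\to A^i(M)$ is surjective, and the kernel of $\kappa$ on $\Rcal^i_m$ maps to zero in $\Rcal^i_{Cm}$.
\end{theorem}

\begin{proof}
The map $\varphi_*\rho^*$ is surjective and commutes with $\kappa$. By Theorem~\ref{thm:jets}, it suffices to construct, at each level, a map $\psi:R^i_m\to\Rcal^i_m$ with $\psi(\varphi_*\rho^*\gamma)=\gamma$.

By Lemma~\ref{lem:diag}, the relations (S) and (D), and induction on $a$, the kernel of $\rho^*$ vanishes in $\Rcal_m$. Suppose that $\varphi_*\rho^*\gamma=0$. Applying $\varphi^*$ shows that the symmetrization of $\gamma$ lies in $\ker\rho^*$. So $\gamma$ vanishes in $\Rcal_m$, and $\psi$ is well defined on each $A^*(J_a)$.

Apply Lemma~\ref{lem:diag} over the base $\Ccal^b$. Every class on $J_a\times\Ccal^{(b)}$ is then obtained, by pull-back and push-forward, from a class $\gamma$ on $\Xcal^a\times\Ccal^b$. By flat base change, $\psi$ sends the two sides of \eqref{eq:rel} to the push-forward of $\gamma$ to $\Xcal^a$ and to its pull-back to $\Xcal^{a+b}$. These agree by (F).
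\end{proof}

\begin{theorem}\label{thm:genuszero}
For $i\ge0$ and $d\ge C^3(i+1)$, we have $\Rcal^i(X)\cong A^i(\Mcal_0(X,d))$.
\end{theorem}

\begin{proof}
In genus zero $\Bcal=B(\GL_2/\mu_d)$, and with rational coefficients we may use $\GL_2$ instead. Then $\Ccal$ is the bundle of lines in the standard representation $E$, and $L=\Ocal(d)$. Put
\[
c_1=d\,c_1(E),\qquad c_2=d^2c_2(E).
\]
The projective bundle formula and \eqref{eq:torus} give
\[
A^*(\Xcal^a)=\frac{A^*(X^a)[c_1,c_2]}{(h_j^2+c_1h_j+c_2)_j},\qquad[H_{12}]=\frac{h_1+h_2+c_1}d .
\]
For $\gamma\in A^*(X^a)$, let $\langle\gamma\rangle$ be the class of $d^{-a}\gamma$. Relation (F) becomes $\langle\gamma\times1\rangle=0$ and $\langle\gamma\times h\rangle=\langle\gamma\rangle$. Relation (D) becomes the second relation in \eqref{eq:R2}. Hence, for every $d$,
\[
\varinjlim_m\Rcal^i_m=\Rcal^i(X),
\]
and the filtration by level is independent of $d$. The map $\kappa$ carries exterior products to products.

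Let $\Rcal'\subset\Rcal^i(X)$ be the span of the classes of level at most $C(i+1)$. Apply Theorem~\ref{thm:rational} with $m=i+1$ and with $m=C(i+1)$. It shows that $\Rcal'\to A^i(\Mcal_0(X,d))$ is an isomorphism for every $d\ge C^3(i+1)$.

It remains to see that $\Rcal'=\Rcal^i(X)$. Given $x\in\Rcal^i(X)$, choose $d$ very large compared to $i$ and to the level of $x$. There is $x'\in\Rcal'$ with $\kappa(x')=\kappa(x)$, and Theorem~\ref{thm:rational} gives $x=x'$.
\end{proof}

\section{Examples}

In this section $g=0$ and $n=\dim X$.

\subsection{Ambient classes and torsion}
The relations \eqref{eq:R1} and \eqref{eq:R2} give $\langle h^{j+1}\rangle=s_j$, where
\[
\sum_{j\ge0}s_j=\frac1{1+c_1+c_2}.
\]
Since $h^{n+1}=0$, we have $s_n=s_{n+1}=0$. Applied to $X=\Pro^n$, the definition of $\Rcal(X)$ yields $\Q[c_1,c_2]/(s_n,s_{n+1})$. This is the Chow ring of the Grassmannian of lines, in agreement with \cite{Pan}.

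Part (1) of the Main Theorem does detect torsion. Let $p>\delta$ be a prime dividing $d$. The class $c_2(\pi_*T_\pi)$ is nilpotent rationally, since $s_n=s_{n+1}=0$. A cyclic $d$-fold cover of a free line in $X$ is a smooth point whose stabilizer contains $\mu_p$. There the class restricts to $-x^2\in A^*(B\mu_p)=\Z[x]/(px)$. Its high powers are therefore nonzero torsion classes over $\Z[1/\delta!]$.

\subsection{The case of cubic hypersurfaces}\label{sec:cubics}
Let $X$ be a smooth cubic. Its Chow motive is $\bigoplus_{j=0}^n\Q(-j)\oplus\mathfrak p$, where $\mathfrak p$ is the primitive part and $h\cdot\mathfrak p=0$. By \cite{Dia,FLV}, multiplication on $\mathfrak p\otimes\mathfrak p$ is $\omega\cdot h^n$ for a perfect pairing $\omega$. The categorical dimension $\chi$ of $\mathfrak p$ is the primitive Betti number up to sign, so $\chi\ne0,1$.

\begin{theorem}
Let $X\subset\Pro^r$ be a smooth cubic with $r\ge240$. For $d\ge C^3(i+1)$,
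\[
A^i(\Mcal_0(X,d))_\Q\cong G^i\oplus\bigoplus_{j=0}^{n-2}A^{i+1-j}(\mathfrak p)\oplus\bigoplus_{a\ge2}A^{i+a}(\Sym^a\mathfrak p),
\]
where $G=\Q[c_1,c_2]/(s_n,\,s_{n+1},\,c_1^{n-2}s_{n-1})$.
\end{theorem}

\begin{proof}
After eliminating the $\langle h^j\rangle$, the ring $\Rcal(X)$ is a quotient of
\[
\bigoplus_{a\ge0}A^{*+a}(\Sym^a\mathfrak p)[c_1,c_2].
\]
Its relations are images of morphisms of motives. We record them by writing $v,v',v''$ for tensor factors $\mathfrak p(1)$. They are generated by
\[
s_n=s_{n+1}=0,\qquad c_2v=0,\qquad c_1vv'=\omega(v,v')s_{n-1}.
\]
The remaining instances of \eqref{eq:R2} follow from these and the recursion $s_{j+1}+c_1s_j+c_2s_{j-1}=0$.

Computing $c_1vv'v''$ in two ways gives
\[
\omega(v,v')s_{n-1}v''=\omega(v,v'')s_{n-1}v'.
\]
Contracting $v,v'$ with the inverse of $\omega$, we obtain $(\chi-1)s_{n-1}v''=0$. Since $s_{n-1}\equiv\pm c_1^{n-1}$ modulo $c_2$, and $\chi\neq0,1$, it follows that
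\[
c_1^{n-1}v=0,\qquad c_1vv'v''=0,\qquad c_1^{n-2}s_{n-1}=0.
\]
Impose these together with $s_n=s_{n+1}=c_2v=0$. The remaining relation $c_1vv'-\omega(v,v')s_{n-1}$ is then killed by $v''$, by $c_2$ and by $c_1^{n-2}$. Its multiples eliminate exactly the summands $c_1^j\Sym^2\mathfrak p$ with $1\le j\le n-2$. This leaves the stated direct sum.
\end{proof}

Over $\mathbb C$, a motive with finite-dimensional Chow groups is a sum of Tate motives; see \cite{Via}. The Hodge structure of $\mathfrak p$ shows that it is not such a sum. So some of the groups $A^i(\Mcal_0(X,d))_\Q$ are infinite-dimensional, although each is independent of $d$ for $d$ large.

The ring $\Rcal(X)$ is defined with no hypothesis on the dimension of $X$, which suggests the following.

\begin{question}
Does Theorem~\ref{thm:genuszero} hold for every smooth Fano complete intersection of dimension at least three, once $\Mcal_0(X,d)$ is replaced by the locus of very free maps?
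\end{question}

\end{document}
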